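\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\bL{\mathbb{L}}
\def\fH{\widetilde{\mathfrak{H}}^1_{p,\theta}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\bn{\mathbf{n}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Sharp weights for measurable coefficients]{The sharp range of weights in the non-zero boundary value problem for parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem with data in $W_p^{s/2,s}$ for divergence form parabolic equations with measurable coefficients whenever $k^2<(p-1)s/(1-s)<k^{-2}$, where $k\in(0,1)$ measures the distortion of the coefficients in the normal direction.
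Neither bound can be improved if $n\ge2$ and $1+k\le p\le 1+1/k$, nor for any $p$ if $n\ge 1+k^{-2}$.
As an application, we show that caloric measure has dimension at least $n+1-k^2$, which carries a planar theorem of Smirnov and Prause to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

We study how rough, and how smooth, the data $g$ may be in the problem
\begin{equation}\label{eq:main}
u_t=\Div(aDu)\ \text{ in }(0,T)\times\Omega,\qquad u=g\ \text{ on }(0,T)\times\partial\Omega,\qquad u(0,\cdot)=0,
\end{equation}
when the symmetric, uniformly elliptic matrix $a(t,x)$ is only measurable.
The framework is that of Krylov's weighted spaces \cite{Kr99}, in which $Du$ is measured in $L_p$ with the weight $\rho^{\theta-n}$, $\rho(x)=\operatorname{dist}(x,\partial\Omega)$.
D.~Kim, K.-H.~Kim, and Woo \cite{KKW} proved that the corresponding trace space is $W_p^{s/2,s}$, where
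\begin{equation}\label{eq:theta}
\theta=n-1+p-sp,\qquad 0<s<1.
\end{equation}
Together with the theory for zero boundary values \cite{Kr99,KK,KL14,DK}, their theorem solves \eqref{eq:main} in $C^1$ domains for all $s\in(0,1)$, provided that $a$ is continuous in $x$ or has small mean oscillation.
It also applies to any other class of coefficients for which the admissible weights are known \cite[Remark 7.3]{KKW}.
For coefficients that keep oscillating near the boundary, the full range is lost, even if they are smooth in the interior, and the boundary measure of the operator can be singular \cite{CFK}.
As far as we know, the range that survives has not been determined for any $p$.

In this paper we find this range in terms of one number.
To describe it, let $\Omega$ be convex or $C^1$, let $\bn=D\rho$, and suppose that, near $\partial\Omega$ and for a constant $\nu>0$,
\begin{equation}\label{eq:normal}
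\nu^{-1}a\bn\cdot\bn+\nu\,a^{-1}\bn\cdot\bn\le K+K^{-1},\qquad k=\frac{K-1}{K+1}.
\end{equation}
This holds if the eigenvalues of $a$ lie in $[\nu/K,\nu K]$, but it allows the tangential conductivities to be as large or as small as one likes.
We prove that \eqref{eq:main} is uniquely solvable for every $g\in W_p^{s/2,s}$, $1<p<\infty$, if
\begin{equation}\label{eq:range}
k^2<\frac{(p-1)s}{1-s}<\frac1{k^2}.
\end{equation}
No regularity of $a$ is needed if the gradient is averaged over Whitney cylinders (Theorem \ref{thmA}).
The solution belongs to the space $\fH$ of \cite{KKW} as soon as the interior $L_p$-estimate holds, which is always so for $p=2$ (Theorem \ref{thmB}).
Both theorems are proved in Lipschitz domains under a more flexible form of \eqref{eq:normal}.

We then show that \eqref{eq:range} is optimal in the class \eqref{eq:normal} (Theorem \ref{thmC}).
Beyond the upper bound, there can be no solution for $g=t$.
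Beyond the lower bound, the solution is not controlled by $g$ even in $L_1$.
The examples are independent of time and smooth inside the domain.
They cover $2K/(K+1)\le p\le 2K/(K-1)$ in every dimension $n\ge2$, and every $p$ if $n\ge1+k^{-2}$.
Remark \ref{rem:limits} lists the cases that remain.

A consequence of \eqref{eq:range} is that caloric measure vanishes on sets of parabolic dimension less than $n+1-k^2$.
For time-independent coefficients, elliptic measure vanishes on sets of dimension less than $n-1-k^2$ (Theorem \ref{thmD}).
In the half plane, for coefficients with determinant one and eigenvalues in $[1/K,K]$, the latter statement is the bound $1-k^2$ for the compression of dimension by quasisymmetric maps, due to Smirnov \cite{Sm} and Prause \cite{Pr}.
Our exponents also agree with the distortion spectrum found by Prause and Smirnov \cite{PS}.
Those proofs use holomorphic motions.
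Ours uses real variables only, and allows any dimension and measurable dependence on time.

The idea of combining a weighted energy identity with Hardy's inequality is old.
It gives small intervals of weights for measurable coefficients \cite{Ne,Ku}, and it is basic in the theory of stochastic equations \cite{Kr99,KLo,Kim04,Kim14}.
Indeed, the restriction on $\theta$ in \cite{Kim04}, which is caused by gradient noise, has the same algebraic form as the upper bound in \eqref{eq:range}.
We do not use Hardy's inequality itself.
We add the identity behind it to the energy identity, with a multiplier that makes the integrand pointwise positive.
The case of equality tells us how to build the examples: the tangential flux must run against the tangential gradient.
We obtain a subsolution of this kind in closed form and iterate it on a Cantor set.
For elliptic equations with coefficients independent of the transversal variable, Besov data are treated in \cite{BM}, from which we take the use of Whitney averages.
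The range of $p$ in the interior estimate is a separate question; see \cite{Ag,DL} for recent work on it.

Section \ref{setting} contains the definitions and the main results, and Section \ref{pre} some preliminary facts.
The two key ingredients, Propositions \ref{prop:est} and \ref{prop:ex}, are proved in Sections \ref{estimate} and \ref{example}.
We prove the main theorems in Section \ref{proofs} and treat caloric measure in Section \ref{app}.

We write $x=(x_1,x')$, $p'=p/(p-1)$, and $(h)_E$ for the average of $h$ over $E$.
The operators $D$ and $\Div$ act in $x$.
The letters $N$ and $c$ denote positive constants that may change from line to line.

\section{Function spaces and Main results}\label{setting}

Let $\Omega\subset\bR^n$ be a bounded Lipschitz domain, $T\in(0,\infty)$, and $\Omega_T=(0,T)\times\Omega$.
Solutions and data are defined for $t<T$ and vanish for $t\le0$.
Let $1<p<\infty$, and let $s$ and $\theta$ be related by \eqref{eq:theta}.
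By $\bL_{p,\theta}$ we denote the space with the norm
\[
\|h\|_{p,\theta}^p=\int_{\Omega_T}|h|^p\rho^{\theta-n}\,dx\,dt,\qquad\text{so that}\qquad
\|h/\rho\|_{p,\theta}^p=\int_{\Omega_T}|h|^p\rho^{-1-sp}\,dx\,dt.
\]
Its dual is $\bL_{p',\theta'}$, where $\theta'$ corresponds to $(p',1-s)$ by \eqref{eq:theta}.
We write $u\in\fH$ if $u,Du\in\bL_{p,\theta}$ and $u_t=\Div h$ for some $h\in\bL_{p,\theta}$.
The norm is $\|u\|_{p,\theta}+\|Du\|_{p,\theta}+\inf_h\|h\|_{p,\theta}$.
Let $\cB_p^s$ be the subspace of the parabolic Slobodeckij space $W_p^{s/2,s}((-\infty,T)\times\partial\Omega)$ consisting of functions that vanish for $t\le0$.

We use the following results of \cite{KKW}; see Section 2, Theorem 2.8 with $\gamma=1,2$, and Lemma 6.1 there.
The extension constructed in Section 5 of that paper vanishes for $t\le0$ if $g$ does.

\begin{theorem}[\cite{KKW}]\label{thm:trace}
The lateral trace $\cT:\fH\to\cB_p^s$ is bounded, and $\cT u=0$ if and only if $u/\rho\in\bL_{p,\theta}$.
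Every $g\in\cB_p^s$ is the trace of a function $v_0\in\fH$ with
\[
\|v_0\|_{p,\theta}+\|Dv_0\|_{p,\theta}+\|\rho\,\partial_tv_0\|_{p,\theta}\le N\|g\|_{\cB_p^s}.
\]
If $\rho f_0\in\bL_{p,\theta}$, then $f_0=\Div h$ for some $h$ with $\|h\|_{p,\theta}\le N\|\rho f_0\|_{p,\theta}$.
\end{theorem}

Cover $\Omega$ by balls $B=B_r(x)$, $r=\rho(x)/8$, whose doubles $2B$ have bounded overlap.
For each of them divide $(0,T)$ into $\lceil T/r^2\rceil$ equal intervals $I$.
Let $\cQ$ be the family of the cylinders $Q=I\times B$, and put $r_Q=r$ and $Q^*=(3I\cap(-\infty,T))\times2B$.
For $1\le q\le\infty$ set
\[
\|h\|_{p,\theta;q}^p=\sum_{Q\in\cQ}|Q|\,r_Q^{\theta-n}\,(|h|^q)_Q^{p/q},
\]
with the supremum over $Q$ if $q=\infty$.
These norms increase with $q$, and $\|h\|_{p,\theta;p}$ is equivalent to $\|h\|_{p,\theta}$.
Replacing the averages over $Q$ by those over $Q^*$ gives equivalent norms.

Throughout the paper, $a(t,x)$ is a measurable symmetric matrix on $\bR\times\Omega$ with eigenvalues in $[\delta,\delta^{-1}]$ for some $\delta>0$.
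We put $\cL u=\Div(aDu)$ and $\bn=D\rho$; thus $|\bn|=1$ almost everywhere.
We fix $K>1$ and set $k=(K-1)/(K+1)$.

\begin{assumption}\label{asK}
There exist $\rho_0,N_0>0$ and a measurable vector field $b(t,x)$ such that, in $(0,T)\times\{\rho<\rho_0\}$,
\begin{equation}\label{eq:K}
a\bn\cdot\bn+a^{-1}b\cdot b\le(K+K^{-1})\,b\cdot\bn\quad\text{a.e.}
\end{equation}
and $\Div b\le N_0$ in the sense of distributions.
\end{assumption}

The range \eqref{eq:range} can be written as $s_-(p)<s<s_+(p)$, where
\[
s_-(p)=\frac{k^2}{p-1+k^2},\qquad s_+(p)=\frac1{1+(p-1)k^2}.
\]
It contains $s=1/p$, and it is invariant under $(p,s)\mapsto(p',1-s)$.
In terms of weights it reads
\[
n-1+\frac{p(p-1)k^2}{1+(p-1)k^2}<\theta<n-1+\frac{p(p-1)}{p-1+k^2}.
\]

\begin{remark}
If $\Omega$ is convex, then $\Delta\rho\le0$, so \eqref{eq:normal} gives Assumption \ref{asK} with $b=\nu\bn$.
If $\Omega$ is $C^1$, a smooth field that is uniformly close to $\nu\bn$ near $\partial\Omega$ gives the assumption with any $K'>K$.
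This suffices because \eqref{eq:range} is an open condition.
If $\Omega$ is $C^1$ and $a$ is uniformly continuous in $x$, a field that is smooth in $x$ and close to $a\bn$ gives the assumption with every $K>1$, and we recover the full range $0<s<1$.
Finally, in any bounded Lipschitz domain, a smooth inward transversal field gives the assumption with some $K$.
\end{remark}

A \emph{local weak solution} is a distributional solution that belongs to $L_2((-\infty,T);W_2^1(\Omega'))$ for every $\Omega'\Subset\Omega$.
We say that it has \emph{boundary values} $g$ if $(u-v)/\rho\in\bL_{p,\theta}$ for some $v\in\fH$ with $\cT v=g$.
By Theorem \ref{thm:trace}, this does not depend on the choice of $v$.

\begin{theorem}[Measurable coefficients]\label{thmA}
Let Assumption \ref{asK} and \eqref{eq:range} hold.
For every $g\in\cB_p^s$, the equation $u_t=\cL u$ has a unique local weak solution with boundary values $g$.
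It satisfies
\[
\|u\|_{p,\theta}+\|Du\|_{p,\theta;2}\le N\|g\|_{\cB_p^s},
\]
where $N=N(n,p,s,\delta,K,N_0,\rho_0,T,\Omega)$.
\end{theorem}

To remove the averaging we need the interior $L_p$-estimate.

\begin{assumption}\label{asR}
Let $q=\max\{p,p'\}$.
There is $N_1$ such that, for $Q\in\cQ$ and bounded $f,f_0$, every weak solution of $u_t=\cL u+\Div f+f_0$ in $Q^*$ satisfies
\[
(|Du|^q)_Q\le N_1\big(|u/r_Q|^q+|f|^q+|r_Qf_0|^q\big)_{Q^*}.
\]
The same holds with $a(T-t,x)$ in place of $a(t,x)$.
\end{assumption}

This assumption is automatic for $p=2$ and for $p$ close to $2$ \cite{GS}.
It holds for all $p$ if, for instance, $\rho|Da|$ is bounded \cite{Kr07}.
Such coefficients need not have any limit at $\partial\Omega$.

\begin{theorem}[Weighted Sobolev spaces]\label{thmB}
Let Assumptions \ref{asK} and \ref{asR} and \eqref{eq:range} hold.
For every $f\in\bL_{p,\theta}$ and $g\in\cB_p^s$ there is a unique $u\in\fH$ with $u_t=\cL u+\Div f$ and $\cT u=g$.
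It satisfies
\[
\|u\|_{\fH}\le N\big(\|f\|_{p,\theta}+\|g\|_{\cB_p^s}\big),
\]
where $N$ depends on $N_1$ and the quantities in Theorem \ref{thmA}.
\end{theorem}

\begin{theorem}[Sharpness]\label{thmC}
Let $n\ge2$, and suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $s>s_+(p)$ and $kp\,s_+(p)\le\sqrt{n-1}$;
\item[(ii)] $s<s_-(p)$ and $kp's_+(p')\le\sqrt{n-1}$.
\end{enumerate}
Then there exist a smooth bounded convex domain $\Omega$ and a uniformly elliptic symmetric matrix $a=a(x)\in C^\infty(\Omega)$ such that $\rho^l|D^la|$ is bounded for each $l$, \eqref{eq:normal} holds with $\nu=1$, and the conclusions of Theorems \ref{thmA} and \ref{thmB} both fail, with $f=0$, for every $T$.
In case \textup{(i)} there is no solution for $g=t^+$.
In case \textup{(ii)} there are solutions $u_j$ with Lipschitz boundary values $g_j$ such that $\|u_j\|_{L_1(\Omega_T)}/\|g_j\|_{\cB_p^s}\to\infty$.
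\end{theorem}

\begin{remark}\label{rem:limits}
The number $kp\,s_+(p)$ increases with $p$, equals $1$ at $p=1+1/k$, and is always less than $1/k$.
Hence both ends of \eqref{eq:range} are sharp for all $n\ge2$ if $1+k\le p\le1+1/k$, and for all $p$ if $n\ge1+k^{-2}$.
We make no claim about the endpoints $s=s_\pm(p)$, or about an end of the range when the corresponding dimensional condition in Theorem \ref{thmC} fails.
The examples have a large tangential ellipticity ratio.
We do not claim that \eqref{eq:range} is optimal in the smaller class of matrices with eigenvalues in $[1/K,K]$, and in view of \cite{Iv} we do not expect it.
\end{remark}

\section{Preliminaries}\label{pre}

For bounded $f$ and $f_0$, the \emph{variational solution} with data $(f,f_0)$ is the unique $w\in L_2((0,T);\mathring W_2^1(\Omega))$ with
\begin{equation}\label{eq:var}
w_t=\cL w+\Div f+f_0,\qquad w(0,\cdot)=0.
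\end{equation}
It is bounded and continuous up to the boundary \cite[Chapter III]{LSU}.
The \emph{adjoint solution} with bounded data $(h,h_0)$ is defined in the same way by $-z_t=\cL z+\Div h+h_0$, $z(T,\cdot)=0$.
Testing each equation with the solution of the other gives
\begin{equation}\label{eq:dual}
\int_{\Omega_T}(wh_0-Dw\cdot h)=\int_{\Omega_T}(zf_0-Dz\cdot f).
\end{equation}
The family $\cQ$ and our assumptions are invariant under $t\mapsto T-t$.
Thus each estimate for variational solutions also holds for adjoint solutions.

We need two classical local estimates, those of Caccioppoli and Moser \cite{LSU,Mo}.
If $u$ is a weak solution of $u_t=\cL u+f_0$ in $Q^*$, then
\begin{equation}\label{eq:cacc}
(|Du|^2)_Q\le N\big(|u/r_Q|^2+|r_Qf_0|^2\big)_{Q^*}.
\end{equation}
If $f_0=0$, then
\begin{equation}\label{eq:moser}
\sup_Q|u|+r_Q(|Du|^2)_Q^{1/2}\le N(|u|)_{Q^*}.
\end{equation}

\begin{lemma}\label{lem:ext}
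Every $g\in\cB_p^s$ is the trace of a function $v\in\fH$ that is smooth in $(-\infty,T)\times\Omega$ and satisfies
\[
\|v\|_{p,\theta}+\big\||Dv|+\rho|v_t|\big\|_{p,\theta;\infty}\le N\|g\|_{\cB_p^s}.
\]
\end{lemma}

\begin{proof}
Take $v_0$ from Theorem \ref{thm:trace} and put $H=|Dv_0|+\rho|\partial_tv_0|$.
Let $\psi$ be a smooth function with $c\rho\le\psi\le\rho/9$ and $|D\psi|\le N$.
Let $\eta\ge0$ be a smooth function with unit integral and compact support in $(0,1)\times B_1$.
Set
\[
v(t,x)=\int v_0\big(t-\psi(x)^2\tau,\,x-\psi(x)z\big)\,\eta(\tau,z)\,d\tau\,dz.
\]
For $Q=I\times B\in\cQ$, let $\hat Q=(I+(-r_Q^2,0])\times2B$.
These sets have bounded overlap.
Differentiating under the integral, we get $|Dv|+\rho|v_t|\le N(H)_{\hat Q}$ on $Q$.
Moreover, $|v-(v_0)_{\hat Q}|\le N(|v_0-(v_0)_{\hat Q}|)_{\hat Q}$ on $Q$.
Poincar\'e's inequality then gives $\|v-v_0\|_{L_p(Q)}\le Nr_Q\|H\|_{L_p(\hat Q)}$.
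Summing over $Q$, we obtain the estimate and $(v-v_0)/\rho\in\bL_{p,\theta}$.
Hence $\cT v=g$.
\end{proof}

\section{Weighted estimate}\label{estimate}

\begin{proposition}\label{prop:est}
Let Assumption \ref{asK} and \eqref{eq:range} hold.
The variational solution $w$ with bounded data $(f,f_0)$ satisfies
\[
\|w/\rho\|_{p,\theta}\le N\big(\|f\|_{p,\theta;\max\{p,2\}}+\|\rho f_0\|_{p,\theta}\big),
\]
where $N$ is as in Theorem \ref{thmA}.
\end{proposition}

The range \eqref{eq:range} enters only through the following algebraic fact.
We put $\gamma=1-sp$.

\begin{lemma}\label{lem:alg}
Let \eqref{eq:range} hold.
There are $m,c>0$, depending only on $p,s,K,\delta$, such that \eqref{eq:K} implies
\[
(p-1)\,a\xi\cdot\xi+\eta\,\xi\cdot(\gamma a\bn-mp\,b)+msp\,\eta^2\,b\cdot\bn\ge c\,(|\xi|^2+\eta^2)
\]
for all $\xi\in\bR^n$ and $\eta\in\bR$.
\end{lemma}

\begin{proof}
Write $|\zeta|_*^2=a^{-1}\zeta\cdot\zeta$.
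By \eqref{eq:K}, $b\cdot\bn\ge\delta/(K+K^{-1})$.
By the Cauchy--Schwarz inequality it is therefore enough to find $m>0$ and $q_0<1$ such that
\begin{equation}\label{eq:disc}
|\gamma a\bn-mp\,b|_*^2\le q_0\cdot4(p-1)msp\;b\cdot\bn .
\end{equation}
Since $K+K^{-1}=2(1+k^2)/(1-k^2)$, condition \eqref{eq:K} gives
\[
|a\bn-b|_*^2\le\frac{4k^2}{1-k^2}\,b\cdot\bn,\qquad |a\bn+b|_*^2\le\frac{4}{1-k^2}\,b\cdot\bn.
\]
If $\gamma\ne0$, take $m=|\gamma|/p$.
For $\gamma>0$, \eqref{eq:disc} follows from $(1-sp)k^2<(1-k^2)(p-1)s$, which is $s>s_-(p)$.
For $\gamma<0$, it follows from $sp-1<(1-k^2)(p-1)s$, which is $s<s_+(p)$.
If $\gamma=0$, any small $m$ will do, because $|b|_*^2\le(K+K^{-1})\,b\cdot\bn$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:est}]
Case 1: $p\ge2$.
Fix $\varepsilon\in(0,1)$; no constant below depends on it.
Set
\[
\psi=\rho+\varepsilon,\qquad \xi=Dw,\qquad \eta=w/\psi,\qquad \Phi=|w|^{p-2}\psi^\gamma .
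\]
Since $w$ is bounded, we may test \eqref{eq:var} with $|w|^{p-2}w\psi^\gamma$.
For almost every $t$ we get
\begin{multline}\label{eq:energy}
\frac1p\frac d{dt}\int_\Omega|w|^p\psi^\gamma+\int_\Omega\Phi\big[(p-1)a\xi\cdot\xi+\gamma\eta\,\xi\cdot a\bn\big]\\
=\int_\Omega\Phi\big[\psi f_0\eta-f\cdot((p-1)\xi+\gamma\eta\bn)\big].
\end{multline}
Let $\chi$ be a Lipschitz function with $0\le\chi\le1$, $\chi=1$ for $\rho\le\rho_0/3$, and $\chi=0$ for $\rho\ge2\rho_0/3$.
The field $b$ is bounded by \eqref{eq:K}.
Hence we may test the inequality $\Div b\le N_0$ with the non-negative function $\chi|w|^p\psi^{\gamma-1}$, which vanishes on $\partial\Omega$.
As $\gamma-1=-sp$, this gives
\begin{equation}\label{eq:hardy}
\int_\Omega\chi\Phi\big[-p\eta\,\xi\cdot b+sp\,\eta^2\,b\cdot\bn\big]\le N\int_\Omega|w|^p\psi^{\gamma-1}.
\end{equation}

Multiply \eqref{eq:hardy} by $m$ and add it to \eqref{eq:energy}.
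The resulting quadratic form is $\chi$ times the form in Lemma \ref{lem:alg} plus $1-\chi$ times the form in \eqref{eq:energy}.
It is at least $c(|\xi|^2+\eta^2)-N(1-\chi)\eta^2$.
Note that $\Phi\eta^2=|w|^p\psi^{\gamma-2}$, that $\psi\ge\rho_0/3$ where $\chi<1$, and that $\psi^{\gamma-1}\le\epsilon\psi^{\gamma-2}+\epsilon^{-1}\psi^\gamma$ for any $\epsilon>0$.
Young's inequality therefore gives
\[
\frac d{dt}\int_\Omega|w|^p\psi^\gamma+c\int_\Omega|w|^p\psi^{\gamma-2}\le N\int_\Omega|w|^p\psi^\gamma+N\int_\Omega\Phi\,F^2,\qquad F=|f|+\psi|f_0|.
\]
Since $\gamma+p-2=\theta-n$, we have
\[
\Phi F^2=|\eta|^{p-2}F^2\psi^{\theta-n}\le\epsilon|w|^p\psi^{\gamma-2}+N(\epsilon)F^p\psi^{\theta-n}.
\]
We absorb the first term and apply Gronwall's inequality to obtain
\[
\int_{\Omega_T}|w|^p\psi^{-1-sp}\le N\int_{\Omega_T}F^p\psi^{\theta-n}.
\]
Now let $\varepsilon\to0$.
On the right we use dominated convergence, which applies because the data are bounded and $\theta-n>-1$.

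Case 2: $p<2$.
Let $z$ be the adjoint solution with data $(0,\phi)$, $\phi\in C_0^\infty(\Omega_T)$.
The pair $(p',1-s)$ satisfies \eqref{eq:range}.
By Case 1 and \eqref{eq:cacc}, since $p'>2$,
\[
\|z/\rho\|_{p',\theta'}+\|Dz\|_{p',\theta';2}\le N\|\rho\phi\|_{p',\theta'}.
\]
By \eqref{eq:dual} and H\"older's inequality,
\[
\Big|\int_{\Omega_T}w\phi\Big|\le N\big(\|f\|_{p,\theta;2}+\|\rho f_0\|_{p,\theta}\big)\|\rho\phi\|_{p',\theta'}.
\]
Taking the supremum over $\phi$ finishes the proof.
\end{proof}

\section{Coefficients with slow boundary decay}\label{example}

In this section $n\ge2$, and we write $y=x_1$.
Let $\cA$ be the set of positive definite symmetric matrices with
\[
a^{11}+(a^{-1})^{11}\le K+K^{-1}.
\]
This set is convex and contains the identity matrix $I$.

\begin{proposition}\label{prop:ex}
Let $s>s_+(p)$ and $kp\,s_+(p)\le\sqrt{n-1}$.
There exist $L\ge1$, $\ell\in(0,1/4)$, $\mu_0>0$, and an integer $M$ with
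\begin{equation}\label{eq:growth}
M\mu_0^p\,\ell^{\,n-1-sp}>1,
\end{equation}
and a smooth, uniformly elliptic $a:\{y>0\}\to\cA$, with the following properties.
\begin{enumerate}
\item[(a)] $y^l|D^la|$ is bounded for each $l$, and $a=I$ if $y>2$ or $|x'|>2L$.
\item[(b)] For each $j\ge1$ there is a set $X_j\subset\{|x'|\le L\}$ of $M^j$ points, at mutual distance at least $4\ell^j$, such that every positive continuous weak supersolution $Z$ of $\cL Z=0$ in $\{0<y<2,\ |x'|<3L\}$ satisfies
\[
Z\ge c\mu_0^j\quad\text{in }B_{\ell^j/4}(\ell^j/2,x'),\quad x'\in X_j,
\]
with $c>0$ independent of $j$.
\end{enumerate}
\end{proposition}

We first fix some parameters.
The numbers $\kappa_0=(1-k^2)s_+(p)^2$ and $\alpha_0=(kp\,s_+(p))^2$ satisfy
\[
\sqrt{(1-k^2)\kappa_0}+k\sqrt{\alpha_0}=1,\qquad \alpha_0+p\kappa_0=p\,s_+(p),\qquad\alpha_0\le n-1.
\]
Increasing $\kappa_0$ a little, and then decreasing $\alpha_0$ a little, we find $\kappa>0$ and $\alpha\in(0,n-1)$ with
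\begin{equation}\label{eq:par}
H_0:=\big(\sqrt{(1-k^2)\kappa}+k\sqrt\alpha\,\big)^2>1,\qquad\alpha+p\kappa<sp.
\end{equation}
Put $\beta=\alpha/(n-1)<1$ and $\varepsilon=(1-H_0^{-1})/(1+\alpha)<1$.
For a small $h>0$, to be chosen last, define
\[
R=|x'|+h^\beta,\qquad\tau=(R/y^\beta)^\varepsilon,\qquad U=y^\kappa\exp\Big(-\frac{n-1}\varepsilon\,\tau\Big).
\]
With $\sigma=\kappa+\alpha\tau$, we have
\begin{equation}\label{eq:dU}
yU_y=\sigma U,\qquad RU_R=-(n-1)\tau U .
\end{equation}

\begin{lemma}\label{lem:U}
There is a measurable $a:\{h\le y\le1\}\to\cA$, uniformly elliptic on bounded sets, such that $J=aDU$ satisfies $J_1=U_y$ and $\Div J\ge0$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $e=x'/|x'|$ and $\lambda=kU_y/|U_R|$.
The function $\lambda$ is positive and continuous.
Define $a$ by
\[
a\zeta\cdot\zeta=\frac{(1+k^2)(\zeta_1^2+\lambda^2|\zeta'|^2)+4k\lambda\,\zeta_1\,\zeta'\cdot e}{1-k^2}.
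\]
Then $a^{11}=(1+k^2)/(1-k^2)$.
The minimum of $a\zeta\cdot\zeta$ over $\{\zeta_1=1\}$ is $(1-k^2)/(1+k^2)$, so $(a^{-1})^{11}=a^{11}$ and $a\in\cA$.
Since $DU=U_y(1,-ke/\lambda)$, we find
\[
J=(U_y,Fe),\qquad F=k\lambda U_y=\frac{k^2\sigma^2RU}{(n-1)\tau y^2}.
\]
The field $Fe$ points away from the axis $x'=0$, so the singular part of its divergence is non-negative.
Off the axis, since $F>0$ and $|x'|\le R$,
\[
\Div J=U_{yy}+F_R+\frac{n-2}{|x'|}F\ge U_{yy}+R^{2-n}(R^{n-2}F)_R.
\]
Using \eqref{eq:dU}, $y\tau_y=-\varepsilon\beta\tau$, and $R\tau_R=\varepsilon\tau$, we compute
\begin{align*}
\frac{y^2U_{yy}}U&=\sigma^2-\sigma-\frac{\varepsilon\alpha^2\tau}{n-1},\\
\frac{y^2R^{2-n}(R^{n-2}F)_R}U&=k^2\sigma^2\,\frac{1-\tau}\tau+\frac{\varepsilon k^2}{n-1}\Big(\alpha^2\tau-\frac{\kappa^2}\tau\Big).
\end{align*}
Let $H=(\kappa+\alpha\tau)(1-k^2+k^2/\tau)$.
By the Cauchy--Schwarz inequality, $H\ge H_0>1$.
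Also $\alpha^2\tau\le\alpha\sigma H$ and $k^2\kappa^2/\tau\le\sigma H$.
Therefore
\[
\frac{y^2\Div J}U\ge\sigma H-\sigma-\varepsilon\Big(\alpha^2\tau+\frac{k^2\kappa^2}\tau\Big)\ge\sigma H\big(1-H_0^{-1}-\varepsilon(1+\alpha)\big)=0.
\]
The lemma is proved.
\end{proof}

The matrix in Lemma \ref{lem:U} degenerates as $h\to0$.
To retain uniform ellipticity we stop at a fixed height $h$ and start again with many small copies.
Set
\begin{gather*}
\Theta=\frac{U(h,0)}{1+\kappa/2},\qquad d=\frac{\kappa\Theta}4,\qquad\mu=\frac d{2(1+\kappa+\alpha)},\qquad \ell=\frac h2,\\
L=\Big(\frac{\varepsilon\log(1/\Theta)}{n-1}\Big)^{1/\varepsilon},\qquad V=(U-\Theta)^+,\qquad P=V(1,\cdot).
\end{gather*}
Since $U(h,0)=e^{-(n-1)/\varepsilon}h^\kappa$, the numbers $\Theta,d,\mu$ are constant multiples of $h^\kappa$, and $1<L\le N(\log(1/h))^{1/\varepsilon}$.
For $y\le1$ we have $0\le V\le1$, and $V=0$ if $|x'|\ge L$.
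Moreover, $V(h,\cdot)\le V(h,0)=2d$, and there is $c_1>0$, independent of $h$, such that
\[
V(h,x')\ge d\quad\text{for }|x'|\le c_1h^\beta .
\]
Because $\beta<1$, for small $h$ the ball $\{|x'|<c_1h^\beta\}$ is contained in $\{|x'|<L\}$ and contains
\[
M\ge c\,(h^{\beta-1}/L)^{n-1}
\]
disjoint balls $\{|x'-x_i'|<3L\ell\}$.
With $\mu_0=\mu/2$ we obtain
\[
M\mu_0^p\,\ell^{\,n-1-sp}\ge cL^{1-n}h^{\alpha+p\kappa-sp},
\]
where $c$ does not depend on $h$.
By \eqref{eq:par} the right-hand side tends to infinity as $h\to0$.
We now fix $h<1/2$ so small that \eqref{eq:growth} holds.
Put
\[
P_1(x')=\mu\sum_{i=1}^MP\Big(\frac{x'-x_i'}\ell\Big),\qquad S_i(y,x')=\Big(\frac y\ell,\frac{x'-x_i'}\ell\Big).
\]

\begin{lemma}\label{lem:W}
There exist a measurable, uniformly elliptic $a_0:\{y>0\}\to\cA$ and a locally Lipschitz function $W\ge0$ on $\{0<y\le1\}$ such that:
\begin{enumerate}
\item[(a)] $a_0=I$ if $y>1$ or $|x'|\ge L$, and $a_0=a_0\circ S_i$ on $\{y\le\ell,\ |x'-x_i'|<3L\ell\}$;
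\item[(b)] $W(1,\cdot)=P$, $W(\ell,\cdot)=P_1$, $W=0$ for $|x'|\ge L$, and $W\to0$ uniformly as $y\to0$;
\item[(c)] $\Div(a_0DW)\ge0$ in $\{0<y<1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the slab $\{h<y\le1\}$, let $\widetilde W=U-\Theta$, and take the matrix of Lemma \ref{lem:U}.
In the slab $\{\ell<y\le h\}$, let
\[
\widetilde W=V(h,x')-m(x')(h-y),\qquad m=\frac{\max\{V(h,\cdot),d\}-P_1}\ell .
\]
Since $P_1\le\mu\le d/2$, we have
\begin{equation}\label{eq:m}
\frac d{2\ell}\le m\le\frac{2d}\ell .
\end{equation}
Thus $\xi=D_{x'}\widetilde W/m$ is bounded.
In this slab take the matrix given by
\[
a\zeta\cdot\zeta=\zeta_1^2+\lambda_0|\zeta'-\zeta_1\xi|^2
\]
with a small constant $\lambda_0>0$.
It is uniformly elliptic, and it lies in $\cA$ because $a^{11}+(a^{-1})^{11}=2+\lambda_0|\xi|^2$.
The flux $aD\widetilde W=(m(x'),0)$ is divergence free.

In both slabs put $W=\widetilde W^+$.
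Let $a_0$ be the above matrices where $W>0$, and $I$ elsewhere.
The function $W$ is continuous across $y=h$.
Since $V(h,\cdot)\ge d$ on the support of $P_1$, it tends to $P_1$ as $y\downarrow\ell$.
For $y\le\ell$ define, recursively,
\[
W=\mu\,W\circ S_i,\qquad a_0=a_0\circ S_i\qquad\text{if }|x'-x_i'|<3L\ell,
\]
and $W=0$, $a_0=I$ elsewhere.
Set $a_0=I$ for $y>1$.
The matrix $a_0$ takes no new values in the recursion, so it is uniformly elliptic.
Also $W\le\mu^j$ for $y\le\ell^j$.
This gives (a) and (b).

To prove (c), let $\{y_0<y<y_1\}$ be one of the two slabs, and let $\varphi\ge0$ be smooth with bounded support.
In the slab, the flux $J=aD\widetilde W$ satisfies $J_1=\widetilde W_y$, $\Div J\ge0$, and $J\cdot D\widetilde W\ge0$.
Integrate $J$ by parts against $\varphi\min\{1,W/\epsilon\}$ and let $\epsilon\to0$.
We get
\[
\int_{\{y_0<y<y_1\}}a_0DW\cdot D\varphi\le\int_{\{y=y_1,\,W>0\}}\widetilde W_y\,\varphi-\int_{\{y=y_0,\,W>0\}}\widetilde W_y\,\varphi .
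\]
The same inequality holds in all rescaled copies of the slabs.
After summing, it remains to check that on each interface, where $W>0$, the vertical derivative from below does not exceed that from above.
By scaling it suffices to consider $y=h$ and $y=\ell$.
At $y=h$, by \eqref{eq:dU} and \eqref{eq:m},
\[
U_y\ge\kappa\Theta/h=2d/\ell\ge m.
\]
At $y=\ell$, the derivative from below is at most
\[
\frac\mu\ell\sup U_y(1,\cdot)\le\frac\mu\ell\sup_{\tau>0}(\kappa+\alpha\tau)e^{-\tau}\le\frac{\mu(\kappa+\alpha)}\ell\le\frac d{2\ell}\le m .
\]
This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Let $\eta\ge0$ be a smooth function with unit integral and compact support in $\{|z|<1,\ z_1<0\}$.
For $0<\vartheta<1/2$ set
\[
a_\vartheta(x)=\int a_0(x+\vartheta yz)\,\eta(z)\,dz.
\]
By convexity, $a_\vartheta$ takes values in $\cA$ and has the ellipticity bounds of $a_0$.
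It is smooth and satisfies (a) of the proposition.
Also $a_\vartheta\to a_0$ almost everywhere as $\vartheta\to0$.
Let
\[
\cC=\{0<y<1,\ |x'|<2L\},\qquad\cC_i=S_i^{-1}(\cC).
\]
The cylinders $\cC_i\subset\cC$ are disjoint.
Since the mollification only looks downwards, Lemma \ref{lem:W} (a) gives $a_\vartheta=a_\vartheta\circ S_i$ in $\cC_i$.

For $0\le\vartheta<1/2$, let $z_\vartheta$ solve $\Div(a_\vartheta Dz_\vartheta)=0$ in $\cC$, with boundary values $P$ on the top and $0$ on the rest of $\partial\cC$.
These functions are continuous in $\overline\cC$ and positive in $\cC$ \cite[Chapter 8]{GT}.
By Lemma \ref{lem:W} and the comparison principle, $z_0\ge W$.
As $\vartheta\to0$, we have $z_\vartheta\to z_0$ in $W_2^1(\cC)$.
By the De Giorgi--Nash theorem the convergence is locally uniform.
Hence we can fix $\vartheta>0$ so that $z=z_\vartheta$ satisfies
\[
z\ge z_0/2\ge P_1/2\quad\text{on the compact set }\{\ell\}\times\operatorname{supp}P_1 .
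\]
Take $a=a_\vartheta$.
In $\cC_i$, the function $z\circ S_i$ solves the same equation as $z$.
By the last inequality and the maximum principle,
\[
z\ge\mu_0\,z\circ S_i\quad\text{in }\cC_i .
\]
Iterating, we obtain $M^j$ disjoint cylinders of height $\ell^j$ and radius $2L\ell^j$, in each of which $z$ is at least $\mu_0^j$ times a rescaled copy of $z$.
Let $X_j$ be the set of the centers of their bases.
As $z\ge c$ in $B_{1/4}(1/2,0)$, the bound in (b) holds for $z$.
If $Z$ is as in (b), then $Z\ge cP$ on the top of $\cC$.
Hence $Z\ge cz$ in $\cC$, and the proposition is proved.
\end{proof}

\section{Proof of Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $v$ from Lemma \ref{lem:ext}.
Let $w_j$ be the variational solution with the bounded data $1_{\rho>1/j}(aDv,-v_t)$.
By Lemma \ref{lem:ext} and Proposition \ref{prop:est}, $w_j/\rho$ converges in $\bL_{p,\theta}$ to some $w/\rho$, and $\|w/\rho\|_{p,\theta}\le N\|g\|_{\cB_p^s}$.
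The function $v+w_j$ solves the homogeneous equation where $\rho>1/j$.
By \eqref{eq:moser}, these functions and their gradients converge in $L_2(Q)$ for each $Q\in\cQ$.
Thus $u=v+w$ is a local weak solution with boundary values $g$, and $\|u\|_{p,\theta}\le N\|g\|_{\cB_p^s}$.
Applying \eqref{eq:moser} to $u-(v)_Q$, we obtain
\[
(|Du|^2)_Q^{1/2}\le N(|w|/\rho)_{Q^*}+N\sup_{Q^*}\big(|Dv|+\rho|v_t|\big).
\]
Summing the $p$-th powers with the weights $|Q|r_Q^{\theta-n}$ gives the gradient estimate.

For uniqueness, let $w$ be a local weak solution with $w/\rho\in\bL_{p,\theta}$.
Let $\phi\in C_0^\infty(\Omega_T)$, and let $z$ be the adjoint solution with data $(0,\phi)$.
By Proposition \ref{prop:est}, $z/\rho\in\bL_{p',\theta'}$.
Choose $\zeta\in C_0^\infty(\Omega)$ with $\zeta=1$ for $\rho\ge2\epsilon$, $\zeta=0$ for $\rho\le\epsilon$, and $|D\zeta|\le N/\epsilon$.
Testing the two equations with $\zeta z$ and $\zeta w$, we get, for small $\epsilon$,
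\begin{equation}\label{eq:green}
\int_{\Omega_T}w\phi=\int_{\Omega_T}(w\,aDz-z\,aDw)\cdot D\zeta .
\end{equation}
Near the support of $D\zeta$ both equations are homogeneous.
We apply \eqref{eq:moser} to $w$, and its time-reversed form to $z$, on the cylinders that meet this support.
By H\"older's inequality, the right-hand side of \eqref{eq:green} is then at most
\[
N\|1_{\rho<N\epsilon}\,w/\rho\|_{p,\theta}\,\|z/\rho\|_{p',\theta'} .
\]
This tends to zero with $\epsilon$, so $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We claim that variational solutions with bounded data satisfy
\begin{equation}\label{eq:full}
\|w/\rho\|_{p,\theta}+\|Dw\|_{p,\theta}\le N\big(\|f\|_{p,\theta}+\|\rho f_0\|_{p,\theta}\big).
\end{equation}
For $p\ge2$, this follows from Proposition \ref{prop:est} and Assumption \ref{asR}, summed over $\cQ$.
For $p<2$, it follows from \eqref{eq:dual} and the estimate \eqref{eq:full} for adjoint solutions with the exponents $(p',\theta')$.

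By density, \eqref{eq:var} has a solution satisfying \eqref{eq:full} whenever the right-hand side of \eqref{eq:full} is finite.
By the equation and Theorem \ref{thm:trace}, this solution lies in $\fH$, with the same bound, and has zero trace.
Let $v$ be as in Lemma \ref{lem:ext}, and let $w$ correspond to the data $(f+aDv,-v_t)$.
Then $u=v+w$ is the required solution.

The difference $w$ of two solutions satisfies $w/\rho,Dw\in\bL_{p,\theta}$.
With $z$ as in the previous proof, $z/\rho,Dz\in\bL_{p',\theta'}$ by \eqref{eq:full}.
These are dual integrability classes, so \eqref{eq:green} holds by mollification in $x$.
Its right-hand side tends to zero by H\"older's inequality.
Hence $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Apply Proposition \ref{prop:ex} with $(p,s)$ in case (i), and with $(p',1-s)$ in case (ii).
The latter is possible because $1-s_-(p)=s_+(p')$.
Let $\Omega\subset\{y>0\}$ be a smooth bounded convex domain containing $\{0<y<10L,\ |x'|<10L\}$.
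On the set $\{0<y\le2,\ |x'|\le3L\}$ we have $\rho=y$, and outside it $a=I$.
Thus \eqref{eq:normal} holds with $\nu=1$, and Assumptions \ref{asK} and \ref{asR} are satisfied.

For a Lipschitz function $v$ that vanishes for $t\le0$, let $u[v]$ be the sum of $v$ and the variational solution with data $(aDv,-v_t)$.
By \eqref{eq:full}, $u[v]$ is the solution given by both Theorems \ref{thmA} and \ref{thmB} for the admissible value $s_0=1/p$.
The solution classes grow as $s$ decreases.

Case (i).
Here $s>s_0$.
By uniqueness at $s_0$, a solution with boundary values $t^+$ must be $u[t^+]$.
So it suffices to show that $w=t-u[t^+]$ has $w/\rho\notin\bL_{p,\theta}$.
We have $w_t=\cL w+1$ with zero initial and boundary values, and $0\le w\le t$.
Put $Z=\int_0^T(T-t)w\,dt$.
Then
\[
\cL Z=\int_0^Tw\,dt-\frac{T^2}2\le0 .
\]
The function $Z$ is continuous, non-negative, and not identically zero, so it is positive in $\Omega$.
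By Proposition \ref{prop:ex} (b) and \eqref{eq:growth},
\[
N\|w/\rho\|_{p,\theta}^p\ge\int_\Omega Z^p\rho^{-1-sp}\,dx\ge c\big(M\mu_0^p\,\ell^{\,n-1-sp}\big)^j\to\infty\quad\text{as }j\to\infty.
\]

Case (ii).
Here $s<s_0$, and \eqref{eq:growth} reads
\[
\Lambda:=M\mu_0^{p'}\ell^{\,n-1-(1-s)p'}>1 .
\]
Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $B_1$, and $\chi=0$ outside $B_2$.
Set
\[
\chi_j(x)=\sum_{x_0'\in X_j}\chi\big(\ell^{-j}(x-(0,x_0'))\big),\qquad v_j=t^+\chi_j,\qquad g_j=\cT v_j,\qquad u_j=u[v_j].
\]
Then $u_j\ge0$ is a solution with boundary values $g_j$ in the sense of both theorems.
The functions $v_j$, $Dv_j$, and $\rho\,\partial_tv_j$ are bounded by $N\ell^{-j}$ and supported in $M^j$ balls of radius $2\ell^j$.
By Theorem \ref{thm:trace},
\begin{equation}\label{eq:gj}
\|g_j\|_{\cB_p^s}^p\le NM^j\ell^{\,j(n-1-sp)}.
\end{equation}

Let $G$ and $\omega$ be the Green function and the elliptic measure of $\cL$ in $\Omega$.
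Let $h_j$ solve $\cL h_j=0$ with boundary values $\chi_j$, and let $x_*=(5,0)$.
By \cite{CFMS}, for $x_0'\in X_j$ and $r=\ell^j$,
\[
\omega^{x_*}\big(\partial\Omega\cap B_r(0,x_0')\big)\ge c\,r^{n-2}\,G\big(x_*,(r/2,x_0')\big).
\]
Proposition \ref{prop:ex} (b) applies to $Z=G(x_*,\cdot)$.
Together with Harnack's inequality, this yields
\begin{equation}\label{eq:hj}
\int_\Omega h_j\,dx\ge c\,h_j(x_*)\ge cM^j\ell^{\,j(n-2)}\mu_0^j.
\end{equation}
The function $\bar u=\int_0^T(T-t)u_j\,dt$ has boundary values $T^3\chi_j/6$ and satisfies $\cL\bar u=\int_0^Tu_j\,dt$.
Hence
\[
\frac{T^3}6\,h_j(x)=\bar u(x)+\int_{\Omega_T}G(x,\xi)\,u_j(t,\xi)\,d\xi\,dt .
\]
Since $\int_\Omega G(x,\xi)\,dx$ is bounded, we get $\int_\Omega h_j\le N\|u_j\|_{L_1(\Omega_T)}$.
Combining this with \eqref{eq:gj} and \eqref{eq:hj}, we arrive at
\[
\|u_j\|_{L_1(\Omega_T)}\ge c\,\Lambda^{j/p'}\|g_j\|_{\cB_p^s}.
\]
Finally, $\|u_j\|_{L_1(\Omega_T)}\le N\|u_j\|_{p,\theta}$ because $\theta-n<p-1$.
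Thus the estimates in Theorems \ref{thmA} and \ref{thmB} fail, and the theorem is proved.
\end{proof}

\section{Dimension of caloric measure}\label{app}

For $X\in\Omega_T$, let $\omega^X$ be the caloric measure of $\partial_t-\cL$.
That is, $\int g\,d\omega^X$ is the value at $X$ of the solution with continuous data $g$ on the parabolic boundary.
We compute Hausdorff dimension in the metric $|x-\tilde x|+|t-\tilde t|^{1/2}$, in which the lateral boundary has dimension $n+1$.

\begin{theorem}\label{thmD}
Let Assumption \ref{asK} hold.
Then $\omega^X(E)=0$ for every $X\in\Omega_T$ and every Borel set $E\subset(0,T)\times\partial\Omega$ of dimension less than $n+1-k^2$.
If $a$ and $b$ are independent of $t$, then the elliptic measure of $\cL$ vanishes on all Borel subsets of $\partial\Omega$ of Hausdorff dimension less than $n-1-k^2$.
\end{theorem}

\begin{proof}
By inner regularity we may assume that $E$ is compact.
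Since $p\,s_-(p)\to k^2$ as $p\to\infty$, we can choose $p\ge2$ and $s\in(s_-(p),1/p)$ with $\dim E<n+1-sp$.
Given $\epsilon>0$, cover $E$ by finitely many parabolic balls centered on $E$, with radii $r_i<1$ such that
\[
\sum_ir_i^{\,n+1-sp}<\epsilon
\]
and such that the doubled balls lie in $\{t>0\}$.
Let $\zeta_i$ be a cut-off function that equals $1$ on the $i$-th ball and vanishes outside its double, with $0\le\zeta_i\le1$ and $r_i|D\zeta_i|+r_i^2|\partial_t\zeta_i|\le N$.
Put $v=\max_i\zeta_i$.
On the support of $\zeta_i$ we have $\rho\le2r_i$, and $\theta-n=p-1-sp\ge0$.
Hence
\[
\|v\|_{p,\theta}^p+\|Dv\|_{p,\theta}^p+\|\rho v_t\|_{p,\theta}^p\le N\sum_ir_i^{\,n+1-sp}\le N\epsilon .
\]
Let $u$ be the sum of $v$ and the variational solution with data $(aDv,-v_t)$.
It is the continuous solution with boundary values $v$, so $\omega^X(E)\le u(X)$.
By \eqref{eq:moser} and Proposition \ref{prop:est},
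\[
u(X)\le N(X)\|u\|_{p,\theta}\le N(X)\,\epsilon^{1/p}.
\]
Letting $\epsilon\to0$ proves the first assertion.

Now let $a$ and $b$ be independent of $t$, and let $E'\subset\partial\Omega$ have dimension less than $n-1-k^2$.
Then $(0,T)\times E'$ has parabolic dimension less than $n+1-k^2$, so its caloric measure is zero for every $T$.
The elliptic measure of $E'$ at $x$ is the limit of $\omega^{(t,x)}((0,t)\times E')$ as $t\to\infty$.
It is therefore zero as well.
\end{proof}

\end{document}
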